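# The matrix–vector complexity of low-rank approximation, up to constant factors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to absolute constants, how many adaptive matrix–vector products are needed for rank-$k$ approximation in every Schatten norm, jointly in the dimension, rank, accuracy and norm. In spectral norm the answer is $\Theta(\min\{n,\,k\log(n/k)/\sqrt\varepsilon\})$. In Frobenius and nuclear norm it is $\Theta(\min\{n,\,k\varepsilon^{-1/3}\log^{2/3}(1/\varepsilon)\})$, which improves both the upper and the lower bound even for $k=1$. This settles the two open questions of Bakshi and Narayanan.

## 1. Problem and results

An algorithm accesses $A\in\mathbb R^{n\times n}$ through exact, adaptive, randomized queries $x\mapsto Ax$ or $x\mapsto A^\top x$. With probability at least $2/3$, it must output an orthonormal $V\in\mathbb R^{n\times k}$ with
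$$\|A(I-VV^\top)\|_p\le(1+\varepsilon)\|A-A_k\|_p. \tag{1}$$
Here $\|\cdot\|_p$ is the Schatten norm and $A_k$ is a best rank-$k$ approximation. Let $Q_p(n,k,\varepsilon)$ be the least worst-case number of queries.

### Previous results

- Musco and Musco [MM15] proved $Q_\infty=O(k\log n/\sqrt\varepsilon)$.
- Bakshi, Clarkson and Woodruff [BCW22] gave the upper bound $\tilde O(kp^{1/6}\varepsilon^{-1/3})$, and the lower bound $\Omega(\varepsilon^{-1/3})$ for fixed $p$.
- For $k=1$, Bakshi and Narayanan [BN23] proved $Q_p=O(p\,\varepsilon^{-1/3}\log(1/\varepsilon))$. They also proved $Q_\infty=\Omega(\log n/\sqrt\varepsilon)$ for $n$ at least about $\varepsilon^{-2}$.
- Simchowitz, El Alaoui and Recht [SAR18] proved $\Omega(k\log n/\sqrt\varepsilon)$ for the related PCA problem, when $n\ge\mathrm{poly}(k,1/\varepsilon)$.
- The best general lower bound is due to Zhang et al. [Z+26]. It is $\Omega(\min\{n,\,kp^{1/6}\varepsilon^{-1/3},\,k\varepsilon^{-1/2}\})$ for $p\ge2$, with a version for each fixed $p<2$. It determines $Q_p$ up to logarithmic factors.

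The first open question in [BN23] asks for the spectral complexity as a function of $k$, $\log n$ and $1/\varepsilon$ simultaneously. The second asks for the dependence on $p$, $\log n$ and $1/\varepsilon$ across the transition from the dimension-free regime to $p=\infty$.

### New results

Put $m=n/k$, $\ell=\log m$, and
$$\Phi=\frac{p^{1/6}}{\varepsilon^{1/3}}\log^{2/3}\Big(e+\frac1{p\varepsilon}\Big),\qquad \Psi=\min\{p,\sqrt{p\ell}\,\}.$$
Both are infinite when $p=\infty$.

**Theorem 1.** There is an absolute $\varepsilon_0>0$ such that, for all $1\le k\le n/2$, $0<\varepsilon\le\varepsilon_0$ and $1\le p\le\infty$,
$$Q_p(n,k,\varepsilon)=\Theta\Big(\min\Big\{n,\ \frac{k\ell}{\sqrt\varepsilon},\ k(\Phi+\Psi)\Big\}\Big),$$
with absolute implied constants. The bound is attained either by reading $A$ or by block Krylov iteration with block size $20k$.

Apart from the cap at $n$, the dimension enters at $p\approx\ell$, through the additive term $k\sqrt{p\ell}$. The spectral rate is reached at $p\approx\ell/\varepsilon$.

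The *energy $k$-PCA* problem of [JKL+24] asks, for positive semidefinite $A$, for a $V$ such that $\operatorname{tr}V^\top AV$ is at least $1-\varepsilon$ times the sum of the top $k$ eigenvalues.

**Theorem 2.** For the same range of $n,k,\varepsilon$, energy $k$-PCA has query complexity $\Theta(\min\{n,k\ell/\sqrt\varepsilon\})$.

### Approach

Our two deflation lemmas are in the style of the lossless deflation argument of Jambulapati, Kumar, Li, Pandey, Pensia and Tian [JKL+24]. They remove one direction at a time and use interlacing to account for each step without loss. Section 2 gives a similar accounting for Schatten norms in both directions, which turns (1) into a question about eigenvectors.

Two further ingredients give the exact logarithms.

- For the lower bound, we hide a Wishart-like matrix among decoy eigenvalues. An algorithm cannot tell decoys from originals, so almost all of its error falls on the decoys. Deleting them turns a constant-accuracy answer into a high-accuracy one, which a determinant argument rules out.
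- For the upper bound, a matrix-valued filter deflates interfering eigenvectors one at a time, at an amortized cost of about $1/k$ of a scalar root each.

### Notation and standard facts

The letters $c,C$ denote absolute positive constants, $|\cdot|$ is the Euclidean norm, and $\mathsf T_j$ is the Chebyshev polynomial of degree $j$. Let $\lambda_1\ge\dots\ge\lambda_n$ be the eigenvalues of $A^\top A$. Let $\mu_1\ge\dots\ge\mu_{n-k}$ be those of its compression to $V^\perp$. For finite $p$ put $\tau=\sum_{i>k}\lambda_i^{p/2}$. Then (1) reads $\sum_i\mu_i^{p/2}\le(1+\varepsilon)^p\tau$.

**(F1)** Cauchy interlacing gives $\lambda_{k+i}\le\mu_i\le\lambda_i$.

**(F2)** [DS01] The singular values of an $a\times b$ standard Gaussian matrix, $a\le b$, lie within $\sqrt a+t$ of $\sqrt b$ with probability at least $1-2e^{-t^2/2}$.

**(F3)** (Szarek; see [Wei17].) The $i$-th smallest singular value of an $N\times N$ standard Gaussian matrix lies in $[ci/\sqrt N,\,Ci/\sqrt N]$ with probability at least $1-e^{-ci}$.

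For odd $J$, define a polynomial $\psi_J$ of degree $(J-1)/2$ by $\psi_J(\sin^2t)=\sin(Jt)/(J\sin t)$. On $[0,1]$,
$$|\psi_J|\le1,\qquad x\psi_J(x)^2\le J^{-2},\qquad \psi_J(x)\ge1-J^2x/2\ \text{ if }J^2x\le1. \tag{2}$$
The last bound uses $\sin u\ge u-u^3/6$ and $\sin t\le t\le\frac\pi2\sin t$.

## 2. Two deflation lemmas

The first lemma says that each deflation step removes at least the energy it finds. For Schatten powers, inequalities of this kind appear in [BCW22]. We also need truncated powers.

**Lemma 1.** Let $f$ be convex and nondecreasing on $[0,\infty)$ with $f(0)=0$, or let $f(x)=x^a$ with $0<a<1$. Let $w_1,\dots,w_k$ be unit vectors whose images $A^\top w_i$ are nonzero and mutually orthogonal. Put $\theta_i=|A^\top w_i|^2$, $v_i=A^\top w_i/\sqrt{\theta_i}$ and $V=[v_1,\dots,v_k]$. Then
$$\sum_i\big(f(\mu_i)-f(\lambda_{k+i})\big)\le\sum_{i\le k}\big(f(\lambda_i)-f(\theta_i)\big).$$

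*Proof.* The claim is that deflation lowers $\operatorname{tr}f(A^\top A)$ by at least $\sum_i f(\theta_i)$. Replacing $A$ by $A(I-v_1v_1^\top)$ leaves $A^\top w_i$ unchanged for $i\ge2$. So by induction it suffices to treat $k=1$. Drop the index and set $\mu_n=0$.

By interlacing, the intervals $[\mu_j,\lambda_j]$ have disjoint interiors. Their total length is $|Av|^2\ge(w^\top Av)^2=\theta$. If $f$ is convex, the integral of $f'$ over their union is at least $\int_0^\theta f'=f(\theta)$.

For $f=x^a$, put $M=AA^\top$. Cramer's rule and Jensen's inequality give, for $s>0$,
$$\prod_j\frac{s+\mu_j}{s+\lambda_j}=s\,v^\top(s+A^\top A)^{-1}v=\frac s\theta\,w^\top M(s+M)^{-1}w\le\frac s{s+\theta}.$$
So the claim holds for the function $\log(1+x/s)$. Now use that $x^a$ is a positive multiple of $\int_0^\infty\log(1+x/s)s^{a-1}ds$. ∎

Say that a subspace *captures* a rank-$k$ orthogonal projector $U$ if it has dimension at most $k$ and contains a subspace of dimension at least $k/2$ on which $|Uy|^2\ge|y|^2/37$.

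**Lemma 2.** Let $0<g\le1/8$. Suppose $I-A^\top A$ has $k$ eigenvalues in $[0,g]$, with spectral projector $U$, and all others in $[4g,1]$. If $p<\infty$, let $R\ge1$ satisfy $\tau\le Rk(1-4g)^{p/2}$. Assume one of the following:

- (a) $p<\infty$ and $g\ge4R\varepsilon$;
- (b) $g\ge8\varepsilon$, and either $p=\infty$ or $pg\ge8\log(2R)$.

Then, from any $V$ satisfying (1), at most $k/\sqrt g$ further queries produce a subspace that captures $U$.

*Proof.* We first show that at most $k/2$ of the $\mu_i$ are at least $1-2g$. For $p=\infty$ this holds because $\mu_1\le(1+\varepsilon)^2(1-4g)<1-2g$.

Suppose it fails for a finite $p$. By (F1), every term of $\sum_i(\mu_i^{p/2}-\lambda_{k+i}^{p/2})$ is nonnegative. So this sum exceeds
$$\frac k2\big((1-2g)^{p/2}-(1-4g)^{p/2}\big)\ge\frac\tau{2R}\big((1+g/2)^p-1\big)\ge\big((1+\varepsilon)^p-1\big)\tau.$$
Under (a), the last step uses convexity of $t\mapsto(1+t)^p-1$. Under (b), it uses $(1+g/2)^p\ge e^{pg/4}\ge2Re^{p\varepsilon}$. This contradicts (1).

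Let $S=(1-2g)I-A^\top A$. It is invertible and has exactly $k$ negative eigenvalues. By the first step, $S$ is positive definite on a subspace of $V^\perp$ of dimension at least $n-3k/2$. The $S$-orthogonal complement of that subspace has dimension at most $3k/2$. It contains the range of $S^{-1}V$. By Sylvester's law of inertia, it also contains a $k$-dimensional subspace on which $S$ is negative definite. Intersecting the two shows that $y^\top S^{-1}y$ is negative definite on a subspace of $\operatorname{range}V$ of dimension at least $k/2$.

Write such a $y$ in an eigenbasis of $I-A^\top A$, whose eigenvalues are $x_i=1-\lambda_i$. Then
$$\sum_{i>k}\frac{y_i^2}{x_i}\le\sum_{i>k}\frac{y_i^2}{x_i-2g}<\sum_{i\le k}\frac{y_i^2}{2g-x_i}\le\frac{|Uy|^2}g.$$
Let $J$ be the largest odd integer at most $g^{-1/2}$, so that $J\ge g^{-1/2}/3$. Put $z=\psi_J(I-A^\top A)y$. By (2), $|Uz|\ge|Uy|/2>0$ and $|(I-U)z|^2\le9|Uy|^2$. Hence the range of $\psi_J(I-A^\top A)V$ captures $U$. ∎

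## 3. High accuracy is hard

Let $W=XX^\top$, where $X$ is an $N\times(N+1)$ standard Gaussian matrix. On the positive definite cone, $W$ has density proportional to $e^{-\operatorname{tr}W/2}$. Its eigenbasis is Haar distributed and independent of its eigenvalues $\xi_1<\dots<\xi_N$, which have density
$$\varpi(\xi)\propto e^{-\sum_i\xi_i/2}\prod_{i<j}(\xi_j-\xi_i).$$

**Lemma 3.** Let $0<\Lambda\le N$ and $j>0$, and let an algorithm make at most $N/2$ queries to $W$. With probability at least $1-e^{-\Lambda^2/64}$, the span of its queries contains no subspace of dimension at least $j$ on which
$$z^\top Wz\le\frac{\Lambda^2}{16N}e^{-\Lambda/j}|z|^2. \tag{3}$$

*Proof.* We may assume the algorithm is deterministic and makes $t=\lfloor N/2\rfloor$ orthonormal queries, which form the columns of $Y$.

We use the fact that the Wishart law is preserved by Schur-complement deflation [BHSW20]. In a basis starting with the first query, write
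$$W=\begin{pmatrix}a&b^\top\\ b&S+bb^\top/a\end{pmatrix}.$$
The density of $(a,b,S)$ is proportional to $e^{-(a+|b|^2/a+\operatorname{tr}S)/2}$. So $a\sim\chi^2_{N+1}$, and $S$ is independent of $(a,b)$ and has the same law as $W$ in dimension $N-1$. The remaining queries $Y'$ amount to adaptive queries to $S$, and $\det(Y^\top WY)=a\det(Y'^\top SY')$. By induction, for *every* algorithm, $\det(Y^\top WY)$ is distributed as a product $Z$ of independent variables $\chi^2_{N+1},\dots,\chi^2_{N+2-t}$.

Put $s=\Lambda/8\le N/8$. Since $(\log\Gamma)''(x)\le1/(x-1)$, for $\nu\ge N/2+2$ we have
$$\mathbb E(\chi_\nu^2)^s\;\mathbb E(\chi^2_\nu)^{-s}=\frac{\Gamma(\nu/2+s)\Gamma(\nu/2-s)}{\Gamma(\nu/2)^2}\le e^{8s^2/N}.$$
Therefore $\mathbb EZ^s\,\mathbb EZ^{-s}\le e^{4s^2}$.

Put $\delta=\Lambda^2/(16N)$. The density of $W+\delta I$ is at most $e^{N\delta/2}$ times that of $W$. Our algorithm can also be viewed as an algorithm querying $W+\delta I$. Hence
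$$\mathbb E\det(Y^\top(W+\delta I)Y)^s\le e^{N\delta/2}\,\mathbb EZ^s.$$
Let $\Delta=\det(Y^\top(W+\delta I)Y)/\det(Y^\top WY)$. Cauchy–Schwarz gives $\mathbb E\Delta^{s/2}\le e^{N\delta/4+2s^2}$.

If a subspace as in (3) exists, then $Y^\top WY$ has at least $j$ eigenvalues at most $\delta e^{-\Lambda/j}$, so $\Delta\ge e^\Lambda$. By Markov's inequality this has probability at most $e^{N\delta/4+2s^2-s\Lambda/2}=e^{-\Lambda^2/64}$. ∎

## 4. Decoys make constant accuracy hard

**Proposition 4.** There are constants $c_*,C_*$ with the following property. Let $k\ge1$, $T\ge C_*$ and $N\ge C_*k\log T$ be integers, and put $g=c_*(k\log T/N)^2$. There is a random symmetric matrix $H$ of order $d\le N+kT^2$ such that:

1. $H$ has $k$ eigenvalues in $[0,g/2]$, with spectral projector $U$, and all others in $[4g,1]$.
2. $\operatorname{tr}e^{-pH}\le kT^2+C_*N/\sqrt p$ for all $p\ge1$.
3. No algorithm making at most $N/4$ queries to $H$ captures $U$ with probability $1/2$ or more.

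*Proof.* Set
$$L=\log T,\qquad r=\lceil C_1kL\rceil,\qquad\sigma=10^{-5}k^2L^2/N,\qquad h=\sigma/r.$$
Take $c_*=10^{-6}/4$, so that $4g=\sigma/(10N)$. We choose $C_1$ large first, and then $C_*$.

**Step 1: a perturbed Wishart matrix.** Draw $\xi$ from $\varpi$, conditioned on
$$\xi_r\le C_0r^2/N,\qquad \xi_i\ge c_0i^2/N\ \text{ for all }i>r,\qquad \xi_N\le9N.$$
For suitable absolute $c_0,C_0$, this event has probability at least $1/2$. This follows from (F2), from (F3) with a union bound, and from interlacing for the extra column of $X$.

For $k<i\le r$, put $a_i=\lceil\xi_i/h\rceil$. Draw independent $\omega_{i1},\dots,\omega_{iT}$ uniformly from $[0,1]$, and set
$$x_{ij}=\sigma+h(a_i+2i+\omega_{ij}).$$
Define
$$x_i=\xi_i/T\ \ (i\le k),\qquad x_i=x_{i1}\ \ (k<i\le r),\qquad x_i=\xi_i+5\sigma\ \ (i>r).$$
Let $B$ have eigenvalues $x_1,\dots,x_N$ and an independent Haar eigenbasis.

For $i>k$, the displacements $x_i-\xi_i$ are nondecreasing and lie in $[\sigma,5\sigma]$. So no difference of eigenvalues shrinks, except those among the first $k$, which are divided by $T$. Hence
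$$\varpi(\xi)\le T^{k(k-1)/2}e^{5N\sigma/2}\,\varpi(x).$$
The vector $x$ determines $\xi_i$ for $i\le k$ and for $i>r$. It confines each other $\xi_i$ to an interval of length $h$. The density of $x$ is $T^k$ times the average of the conditioned density of $\xi$ over this box. Consequently, for every measurable set $\mathcal E$,
$$\Pr(B\in\mathcal E)\le2T^{k^2}e^{5N\sigma/2}\Pr(W\in\mathcal E). \tag{4}$$
Each $a_i$ is $O(r)$, so the vector $a$ takes at most $(Cr)^r$ values.

**Step 2: the decoys.** Let $B'$ be diagonal with entries $x_{ij}$ for $k<i\le r$ and $2\le j\le T$. With an independent Haar orthogonal matrix $O$, put
$$H=O(B\oplus B')O^\top/(10N).$$
For large $T$ we have $Tr\le kT^2$ and $x_k\le C_0r^2/(NT)\le\sigma/8$. This gives the bound on $d$ and property 1. Property 2 follows by bounding $\sum_{i>r}e^{-pc_0i^2/(10N^2)}$ by an integral, since there are at most $Tr$ other eigenvalues.

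Suppose an algorithm violates property 3, and let $\mathcal Y$ be its output. We may assume $\dim\mathcal Y\le k$ always. Let $\Pi_j$ project onto the eigenvectors of $H$ belonging to the $x_{ij}$, $k<i\le r$.

The eigenbasis of $H$ is Haar and independent of $(\xi,\omega)$. Swapping $\omega_{\cdot1}$ with $\omega_{\cdot j}$, together with the corresponding eigenvectors, preserves the joint law and leaves $H$ unchanged. So $\mathbb E\operatorname{tr}(P_{\mathcal Y}\Pi_j)$ does not depend on $j$, and therefore
$$\mathbb E\operatorname{tr}(P_{\mathcal Y}\Pi_1)\le k/T.$$
With probability at least $0.4$, the output captures $U$ and this trace is at most $10k/T$. In that case the compression of $\Pi_1$ to any subspace of $\mathcal Y$ has at most $k/4$ eigenvalues above $40/T$. So there is $\mathcal Y'\subseteq\mathcal Y$ of dimension at least $k/4$ whose unit vectors satisfy
$$|Uy|^2\ge1/37,\qquad|\Pi_1y|^2\le40/T. \tag{5}$$

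**Step 3: deleting the decoys.** For each fixed value of $a$, define an algorithm $\mathcal A_a$ with input $B$. It samples $B'$ and $O$ and simulates the given algorithm on $H$. Each simulated query costs one query to $B$. For $y\in\mathcal Y$, let $y^\circ$ consist of the first $N$ coordinates of $O^\top y$.

Put $b_0=c_0r^2/(10N^2)$. Let $J$ be the least odd integer at least $2/\sqrt{b_0}$, and let $\phi=\psi_J^{\lceil L\rceil}$. By (2), for large $T$:

- $|\phi|\le1$ on $[0,1]$;
- $x\phi(x)^2\le b_0/T$ on $[b_0,1]$;
- $\phi\ge1/2$ on $[0,x_k/(10N)]$, because $J^2x=O(1/T)$ there.

For $y$ in a basis of $\mathcal Y$, the algorithm $\mathcal A_a$ computes $z=\phi(B/(10N))y^\circ$ and then queries $z$. This costs $k+O(kLN/r)$ queries, which is at most $N/4$ when $C_1$ is large. The total is at most $N/2$.

Suppose $a$ has its true value and $y\in\mathcal Y'$ is a unit vector. By (5), $|z|^2\ge1/148$. Splitting the spectrum of $B$ into its three parts gives
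$$z^\top Bz\le x_k+\frac{40x_r}T+\frac{10Nb_0}T=O\Big(\frac{k^2L^2}{NT}\Big).$$
Take $\Lambda=kL/8$ and $j=k/4$. The threshold in (3) is then $k^2L^2/(1024N\sqrt T)$. So for large $T$, these vectors $z$ form a subspace of dimension at least $j$ on which (3) holds for $B$.

Apply (4) and Lemma 3 to each $\mathcal A_a$, and sum over $a$:
$$0.4\le(Cr)^r\cdot2T^{k^2}\exp\Big(2.5\cdot10^{-5}k^2L^2-\frac{k^2L^2}{4096}\Big).$$
As $L\to\infty$, both $r\log(Cr)$ and $k^2L$ are $o(k^2L^2)$, uniformly in $k$. So the right side tends to zero. This is a contradiction once $C_*$ is large. ∎

## 5. The lower bounds

**A baseline of $\Omega(k)$.** Let $A$ be a uniformly random rank-$k$ projector, and consider $q\le k/20$ queries. The queries and replies span an invariant subspace of dimension at most $2q$, on which $A$ has rank at most $q$. Given the transcript, $A$ is rotation invariant on the orthogonal complement. Hence
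$$\mathbb E\operatorname{tr}V^\top AV\le q+k^2/(n-2q)<0.58k.$$
Success in either problem forces $\operatorname{tr}V^\top AV\ge(1-\varepsilon)k$. For $\varepsilon\le0.1$, this cannot happen with probability $2/3$.

**The reduction.** Take $H$ from Proposition 4 with $d\le n$, and let $A=(I-H)\oplus0$. Then $I-A^\top A=(2H-H^2)\oplus I$ satisfies the spectral assumption of Lemma 2. For finite $p$,
$$\tau\le d(1-4g)^{p/2},\qquad \tau\le kT^2+C_*N/\sqrt p. \tag{6}$$
For large $T$, the extra cost in Lemma 2 is $k/\sqrt g=N/(\sqrt{c_*}\log T)\le N/8$. Projecting onto the first $d$ coordinates preserves capturing. So whenever (a) or (b) holds, $Q_p>N/8$. We use two choices of parameters.

**First choice.** We show
$$Q_p=\Omega\big(\min\{n,\ k\ell/\sqrt\varepsilon,\ k\Psi\}\big). \tag{7}$$
Let $\ell'=\min\{\ell,c_1p\}$ for a small constant $c_1$. If $\ell'$ is bounded by a constant, then $n=O(k)$ or $p=O(1)$, and the baseline suffices. Otherwise put
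$$g_0=\max\Big\{8\varepsilon,\frac{16\ell'}p\Big\},\qquad T=\lfloor e^{\ell'/3}\rfloor,\qquad N=\Big\lfloor k\min\Big\{\frac{e^{\ell'}}2,\ \sqrt{\frac{c_*}{g_0}}\,\log T\Big\}\Big\rfloor.$$
For small $c_1$ and $\varepsilon_0$, Proposition 4 applies. We have $g\ge g_0$ and $d\le ke^{\ell'}\le n$. By (6), condition (b) holds with $R=e^{\ell'}$. Therefore
$$Q_p=\Omega\big(k\min\{e^{\ell'},\ \ell'/\sqrt\varepsilon,\ \sqrt{p\ell'}\}\big).$$
If $\ell'=\ell$, this gives (7). If $\ell'=c_1p$, all three terms are $\Omega(p)$, which also gives (7).

**Second choice.** Let $p<\infty$ and $z=1/(p\varepsilon)$, so that $\Phi=\sqrt p\,z^{1/3}\log^{2/3}(e+z)$. For a small constant $c_2$, put
$$N=\lfloor c_2\min\{n,k\Phi\}\rfloor,\qquad R_0=N/(k\sqrt p).$$
Let $C_2$ be a large constant. If $R_0\le C_2$, then $\min\{n,k\Phi\}=O(k\sqrt p)=O(k\Psi)$, and (7) already gives the lower bound in Theorem 1.

Otherwise take $T=\lfloor\sqrt{R_0}\rfloor$. Proposition 4 applies, and $d\le2N\le n$. Also $pg=c_*\log^2T/R_0^2\le1/8$, so $(1-4g)^{p/2}\ge1/2$. By (6) we may take $R=2(1+C_*)R_0$. Condition (a) then holds provided
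$$R_0^3/\log^2R_0\le cz$$
for a small absolute $c$.

To check this, note that $C_2<R_0\le c_2z^{1/3}\log^{2/3}(e+z)$, so $z$ is large. If $R_0\ge z^{1/4}$, the left side is at most $64c_2^3z$. Otherwise it is at most $z/R_0\le z/C_2$. So (a) holds, and $Q_p=\Omega(\min\{n,k\Phi\})$. Together with (7), this proves the lower bound in Theorem 1.

**Energy PCA.** Use the first choice with $p=\infty$. A successful $V$ has $\operatorname{tr}V^\top(I-A)V\le k(\varepsilon+g/2)\le kg$. Since $I-A\succeq4g(I-U)$, we get $\operatorname{tr}V^\top(I-U)V\le k/4$. So $V^\top(I-U)V$ has at most $k/2$ eigenvalues above $1/2$, and the range of $V$ captures $U$. This proves the lower bound in Theorem 2.

## 6. The upper bounds

Reading $A$ costs $n$ queries. For the other two terms of Theorem 1 we use the following algorithm. It suffices to reach accuracy $1+O(\varepsilon)$.

**Algorithm.** Let $M=AA^\top$ and draw a standard Gaussian $G\in\mathbb R^{n\times20k}$. Form $K=K_q=\operatorname{range}[G,MG,\dots,M^qG]$. Let $w_1,\dots,w_k$ be the top eigenvectors of the compression of $M$ to $K$, with eigenvalues $\theta_i$. Output the normalized vectors $A^\top w_i$.

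This uses $O(kq)$ queries. If $\lambda_{2k}=0$, then $K$ contains the range of $A$ and the output is optimal (any zero $A^\top w_i$ is replaced by an arbitrary orthonormal completion). Otherwise Lemma 1 applies almost surely, and we rescale so that $\lambda_{2k}=1$. We work in an eigenbasis of $M$ and write $G_j$ for the $j$-th row of $G$.

### 6.1 The bound $k\ell/\sqrt\varepsilon$

The next lemma combines the Chebyshev analysis of [MM15] with the gap-free Wedin argument used in [AL16, JKL+24].

**Lemma 5.** Let $0<\gamma\le1$ and $q\ge C\log(m/\varepsilon)/\sqrt\gamma$. With probability at least $0.9$,
$$\mu_i\le(1+2\varepsilon)\max\{\lambda_{k+i},\,1+\gamma\}\qquad\text{for all }i.$$

*Proof.* Let $\hat G$ consist of the first $2k$ rows of $G$. By (F2), with probability at least $0.9$ we have $\|G\|\|\hat G^+\|\le C\sqrt m$. For a polynomial $\phi$ of degree $q$ and a vector $a$ supported on those of the first $2k$ coordinates where $\phi(\lambda_i)\ne0$, the vector
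$$\phi(M)\,G\,\hat G^+\phi(M)^{-1}a\in K \tag{8}$$
agrees with $a$ on the first $2k$ coordinates.

Take $\phi(x)=x\mathsf T_{q-1}(x)$. Let $u$ be a unit vector in the span of the right singular vectors with $\lambda_i\ge1+\gamma$, and take $a=Au$. Since $|\phi|\le1$ on $[0,1]$,
$$|(I-P_K)Au|\le C\sqrt m/\mathsf T_{q-1}(1+\gamma)\le\varepsilon^2/6.$$
In particular $\|(I-P_K)A\|\le3$. So $E=A^\top(I-P_K)A$ satisfies $|Eu|\le\varepsilon^2/2$ for all such $u$.

Extend the output to an ordered eigenbasis $v_1,\dots,v_n$ of $A^\top P_KA=A^\top A-E$. Fix $i$, and let $X=[v_{k+i},\dots,v_n]$, with diagonal eigenvalue matrix $\Theta$. Put $s=\max\{\lambda_{k+i},1+\gamma\}$, so that $\|\Theta\|\le s$.

Let $Z$ hold the right singular vectors with $\lambda_j\ge(1+\varepsilon)s$, and let $\Lambda$ be the diagonal matrix of those $\lambda_j$. For $Y=Z^\top X$,
$$\Lambda Y=Y\Theta+Z^\top EX.$$
Hence $\|\Lambda Y\|\le\|\Lambda Y\|/(1+\varepsilon)+\varepsilon^2/2$, which gives $\|\Lambda Y\|\le\varepsilon$. The range of $X$ has codimension $i-1$ in $V^\perp$. Therefore
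$$\mu_i\le\|X^\top A^\top AX\|\le(1+\varepsilon)s+\|Y^\top\Lambda Y\|\le(1+2\varepsilon)s.\qquad∎$$

We may assume $k/\sqrt\varepsilon\le n$, since otherwise we read $A$. Then $\log(m/\varepsilon)=O(\ell)$.

Suppose $p\ge1/\varepsilon$ and take $\gamma=\varepsilon$. Lemma 5 gives $\mu_i\le(1+O(\varepsilon))\lambda_{k+i}$ for $i\le k$, and (F1) gives $\mu_i\le\lambda_i$ for $i>k$. The approximation ratio is thus at most $2^{1/p}(1+O(\varepsilon))=1+O(\varepsilon)$, with $q=O(\ell/\sqrt\varepsilon)$. If $p<1/\varepsilon$, then $\Phi+\Psi=O(\ell/\sqrt\varepsilon)$, so the bound follows from the one proved in §6.2–6.3.

For Theorem 2, run the iteration with $M=A$, let $\lambda_j$ denote the eigenvalues of $M$, and output the $w_i$. Fix $j\le k$ with $\lambda_j>0$. Use (8) with $\phi(x)=\mathsf T_q(x/((1-\varepsilon)\lambda_j))$ and $a$ supported on the first $j$ coordinates. This gives a $j$-dimensional subspace of $K$ whose unit vectors have norm at most $\varepsilon$ on the eigenvalues below $(1-\varepsilon)\lambda_j$. So $\theta_j\ge(1-2\varepsilon)\lambda_j$, which completes the proof of Theorem 2.

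### 6.2 A matrix-valued filter

Now let $p<\infty$. Decrease $\varepsilon$ if necessary so that $\beta=p\varepsilon$ is below a small absolute constant. This adds at most $O(\sqrt p)=O(\Psi)$ to $\Phi$. Put
$$r_0=\beta^{-1/3}\log^{2/3}(1/\beta),\qquad R=\tau/k,\qquad\rho=\min\{R/r_0,1\},\qquad\eta=\beta r_0\rho.$$
Then $\sqrt p\,r_0=\Theta(\Phi)$, and $R\ge1$ because $\lambda_{2k}=1$. Since $\beta r_0^2\le1$ and $\rho\ge1/r_0$, we have $\eta\le\min\{\beta R,\rho^2,1/3\}$.

Call an index $i\le k$ *high* if $\lambda_i\ge1+48\eta/p$. For $j>2k$, call the pair $(i,j)$ *separated* if $i$ is high or $\lambda_j\le1-\eta/p$.

**Lemma 6.** For some $q_0=O(\sqrt p\,r_0)$ there are random vectors $\tilde u_1,\dots,\tilde u_k\in K_{q_0}$ such that:

- $\tilde u_i(j)=\delta_{ij}$ for $j\le2k$;
- $\mathbb E\,\tilde u_i(j)^2\le C\beta^2/k$ for every separated pair $(i,j)$.

*Proof.* **Step 1: change of variable.** Let $a=1-1/(2p)$, $\nu=\lceil2\sqrt p\rceil$, and $y(x)=\mathsf T_\nu(x/a)/\mathsf T_\nu(1/a)$. Since $\mathsf T_\nu(1/a)\ge3$, we have $|y|\le1/3$ on $[0,a]$. On $[a,\infty)$, $y$ is increasing and convex, with $y(1)=1$. Therefore $y(x)\le1-p(1-x)$ on $[a,1]$, and $y(x)\ge1+p(x-1)$ for $x\ge1$.

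Write $y_j=y(\lambda_j)$. For a separated pair, $y_i\ge1+48\eta$ or $y_j\le1-\eta$.

Define $t(y)$, and $\zeta(y)$ with $|\zeta|\le1$, by
$$t(y)=1+\frac{y-1+\eta}{\rho^2}=\frac{\zeta+\zeta^{-1}}2.$$
Then $|\zeta|=1$ on the interval $\mathcal I=[1-\eta-2\rho^2,\,1-\eta]$. Above $\mathcal I$ we have $\zeta\in(0,1)$, and below it $\zeta\in(-1,0)$. Put $\zeta_j=\zeta(y_j)$ and
$$S=\{j>2k:\ 1/3<y_j<1-\eta-2\rho^2\}.$$
Each $j\in S$ has $\lambda_j^{p/2}\ge a^{p/2}\ge1/2$, and $S$ is empty if $\rho=1$. Hence $|S|\le2k\rho r_0$.

**Step 2: removing the indices in $S$.** We build a Blaschke–Potapov product [Pot55] of size $20k\times20k$. Start with $\mathcal B(\zeta)=I$. For each $j\in S$ in turn, let $P_j$ be a rank-one orthogonal projector whose range contains $(G_j\mathcal B(\zeta_j))^\top$, and replace $\mathcal B$ by
$$\mathcal B(\zeta)\Big(I-P_j+\frac{\zeta-\zeta_j}{1-\zeta_j\zeta}P_j\Big).$$
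The final $\mathcal B$ depends only on the rows $G_j$ with $j>2k$. It is analytic with norm at most $1$ on the closed unit disc. It satisfies $G_j\mathcal B(\zeta_j)=0$ for all $j\in S$.

For $\zeta\in(0,1)$, each scalar factor is at least $\zeta$, because $\zeta_j<0$. So $\det\mathcal B(\zeta)\ge\zeta^{|S|}$. Since no singular value exceeds $1$, at least $10k$ of them are at least $\zeta^{|S|/(10k)}$.

**Step 3: passing to a polynomial.** Put $D=\lceil6r_0\sqrt\rho\,\rceil$ and $D'=\lceil D\log_3(3/\rho^2)\rceil$. Then $|S|/(10k)\le D/4$. Also $D+D'=O(r_0)$, because $\sqrt\rho\log(3/\rho^2)$ is bounded.

Write $\mathcal B(\zeta)=\sum_lB_l\zeta^l$. The coefficients are real and $\|B_l\|\le1$. Define
$$P(y)=2\sum_{l=0}^DB_l\,\mathsf T_{D-l}(t(y))=\sum_{l=0}^DB_l(\zeta^{l-D}+\zeta^{D-l}),\qquad F(y)=y^{D'}P(y).$$
The difference $P-\zeta^{-D}\mathcal B$ has no negative powers of $\zeta$. The maximum principle gives
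$$\|P(y)-\zeta^{-D}\mathcal B(\zeta)\|\le2D+3. \tag{9}$$

For $y\ge1$ put
$$\alpha(y)=-\log\zeta(y)=2\operatorname{arsinh}\sqrt{(y-1+\eta)/(2\rho^2)},$$
and let $\alpha_0=\alpha(1)\ge\sqrt{\eta/(2\rho^2)}$. Then $D\alpha_0\ge6\sqrt{\beta r_0^3/2}\ge4\log(1/\beta)$. For small $\beta$ this gives
$$(2D+4)e^{-D\alpha_0/2}\le\beta. \tag{10}$$
If $i$ is high, then $\alpha(y_i)\ge3\alpha_0$, because $\sinh3u\le7\sinh u$ when $0\le\sinh u\le1$.

For $j>2k$, we claim that
$$|G_jF(y_j)|\le\kappa_j|G_j|,\qquad\kappa_j=\begin{cases}2D+4,&y_j\le1-\eta,\\ 2e^{D\alpha_0},&y_j>1-\eta.\end{cases} \tag{11}$$
We always have $|y_j|\le1$, and each case follows from (9):

- If $y_j\in\mathcal I$, then $|\zeta_j|=1$.
- If $j\in S$, then $G_j\mathcal B(\zeta_j)=0$.
- If $y_j$ is below $\mathcal I$ and $j\notin S$, then $|y_j|\le1/3$ and $|\zeta_j|^{-1}\le2|t(y_j)|\le3/\rho^2$. So $|y_j|^{D'}|\zeta_j|^{-D}\le1$.
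- If $y_j>1-\eta$, then $\zeta_j^{-1}\le e^{\alpha_0}$, and we use (10).

For $i\le k$, by (9) and (10), the matrix $F(y_i)$ has norm at most $s_+$ and has $10k$ singular values at least $s_-$, where
$$s_+=2y_i^{D'}e^{D\alpha(y_i)},\qquad s_-=\tfrac12y_i^{D'}e^{3D\alpha(y_i)/4}.$$

**Step 4: interpolation.** Fix $i\le k$. Let $\pi$ be the component of $(G_iF(y_i))^\top$ orthogonal to all $(G_lF(y_l))^\top$ with $l\le2k$, $l\ne i$. Put $h=\pi/|\pi|^2$ and
$$\tilde u_i(j)=G_jF(y_j)h.$$
Then $\tilde u_i(j)=\delta_{ij}$ for $j\le2k$. Writing $F(y)=\sum_lF_ly^l$, we have $\tilde u_i=\sum_ly(M)^lGF_lh\in K_{q_0}$ with $q_0=\nu(D+D')$.

Condition on all rows of $G$ except $G_i$. Then $\pi$ is a centered Gaussian vector. Its principal variances are at most $s_+^2$. By interlacing, at least $8k+1$ of them are at least $s_-^2$. In its principal axes, $\mathbb Ehh^\top$ is diagonal by sign symmetry. Dropping coordinate $b$ from the denominator gives
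$$\mathbb E\frac{\pi_b^2}{|\pi|^4}\le\frac{s_+^2}{s_-^4}\,\mathbb E(\chi^2_{8k})^{-2}\le\frac{Ce^{-D\alpha(y_i)}}{k^2}.$$
By (11) and $\mathbb E|G_j|^2=20k$, we obtain $\mathbb E\,\tilde u_i(j)^2\le C\kappa_j^2e^{-D\alpha(y_i)}/k$. For a separated pair, (10) bounds this by $C\beta^2/k$. ∎

### 6.3 The bound $k(\Phi+\Psi)$

We may assume $k(\Phi+\Psi)\le n$, since otherwise we read $A$. Then $p=O(m^2)$ and $1/\varepsilon=O(m^3)$.

**A damping polynomial.** We choose a level $x_*\in(1,\infty]$ and a polynomial $\chi$ of degree $O(\Psi)$ with
$$\chi(x)\ge\tfrac12x\min\{x,x_*\}^p\ \ (x\ge1),\qquad\sum_{j>2k}(1+p(1-\lambda_j))\chi(\lambda_j)^2\le3\tau. \tag{12}$$
Note that $(1+p(1-x))x^{2p}\le x^{p/2}$ on $[0,1]$. Let $C_3$ be a large constant.

If $p\le C_3\ell$, take $x_*=\infty$ and $\chi(x)=x^{\lceil p\rceil+1}$.

Otherwise put $\gamma=C_3\ell/p$ and $x_*=(1+2\varepsilon)(1+\gamma)$. For large $C_3$ we have $p\ge2$ and $x_*^{p/2}\ge m^{C_3/4}\ge p$. We use the truncated Chebyshev expansion of a monomial, due to Newman and Rivlin (see [SV14]). Let $Z$ be a sum of $\lceil p\rceil$ independent random signs, so that $\mathbb E\,\mathsf T_{|Z|}(x)=x^{\lceil p\rceil}$. Set
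$$\chi(x)=x\,\mathbb E\big[\mathsf T_{|Z|}(x)\,\mathbf 1\{|Z|\le C_4\sqrt{p\ell}\}\big].$$
For large $C_4$, Hoeffding's inequality gives $|\chi(x)|\le x^p+1/(4pm)$ on $[0,1]$. This yields the second part of (12).

For $x=\cosh t\le x_*$, the ratio $\chi(x)/x^{\lceil p\rceil+1}$ is the probability that $|Z|\le C_4\sqrt{p\ell}$ under the law tilted by $e^{tZ}$. Under that law, $Z$ has mean at most $\lceil p\rceil t=O(\sqrt{p\ell})$ and variance at most $\lceil p\rceil$. So the ratio is at least $1/2$. Since $\chi(x)/x$ is nondecreasing on $[1,\infty)$, the first part of (12) follows.

Take $q=C(\Phi+\Psi)$. Then the vectors $u_i=\chi(M)\tilde u_i/\chi(\lambda_i)$ lie in $K$. If $x_*<\infty$, Lemma 5 also applies with this $\gamma$, because $\log(m/\varepsilon)/\sqrt\gamma=O(\sqrt{p\ell})=O(\Psi)$.

**Reduction to an energy deficit.** Let $f(x)=x^{p/2}$ on $[0,x_*]$, continued along its tangent line beyond $x_*$. Put
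$$\mathcal D=\sum_{i\le k}\big(f(\lambda_i)-f(\theta_i)\big).$$
On the event of Lemma 5, each $i$ satisfies $\mu_i\le(1+2\varepsilon)\lambda_{k+i}$ or $\lambda_{k+i}\le\mu_i\le x_*$. If $x_*=\infty$, the second alternative always holds. By (F1), every difference $f(\mu_i)-f(\lambda_{k+i})$ is nonnegative. So Lemma 1 gives
$$\sum_i\big(\mu_i^{p/2}-\lambda_{k+i}^{p/2}\big)\le(e^\beta-1)\tau+\sum_i\big(f(\mu_i)-f(\lambda_{k+i})\big)\le2\beta\tau+\mathcal D. \tag{13}$$

**Bounding the deficit.** For $s>0$, let $I_s=\{i\le k:\lambda_i>s\}$ and
$$e_i(s)=\sum_{j>2k}(s-\lambda_j)_+\,u_i(j)^2.$$
On the vectors $u_i/\sqrt{\lambda_i-s}$, $i\in I_s$, the quadratic form of $M-sI$ is at least $I-\Gamma$, where $\Gamma\succeq0$ and $\Gamma_{ii}=e_i(s)/(\lambda_i-s)$.

Discard the indices with $\Gamma_{ii}\ge1$. In the remaining submatrix, the number of eigenvalues at least $1$ is at most the trace. Hence
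$$\#\{i\le k:\theta_i>s\}\ge|I_s|-\sum_{i\in I_s}\min\{1,\Gamma_{ii}\}.$$
Integrating against $f'(s)\,ds$ gives
$$\mathcal D\le\sum_{i\le k}\int_0^{\lambda_i}f'(s)\min\Big\{1,\frac{e_i(s)}{\lambda_i-s}\Big\}ds. \tag{14}$$

If $i$ is not high, the range $s>1-\eta/p$ contributes at most $f(1+48\eta/p)-f(1-\eta/p)=O(\eta)$. Everywhere else in (14),
$$e_i(s)\le\bar e_i:=\sum_{j:\,(i,j)\text{ separated}}(\lambda_i-\lambda_j)\,u_i(j)^2.$$
We have $p(\lambda_i-\lambda_j)\le(1+p(\lambda_i-1))(1+p(1-\lambda_j))$. So Lemma 6 and (12) give
$$\mathbb E\bar e_i\le C\beta^2R\,\frac{1+p(\lambda_i-1)}{p\,\chi(\lambda_i)^2}.$$
Since $\min\{1,x\}\le\sqrt x$, the rest of the $i$-th integral has expectation at most $\sqrt{\mathbb E\bar e_i}\;\mathcal J_i$, where
$$\mathcal J_i=\int_0^{\lambda_i}f'(s)(\lambda_i-s)^{-1/2}ds.$$
There are two cases.

- If $\lambda_i\le x_*$, the beta integral gives $\mathcal J_i=O(\sqrt p\,\lambda_i^{(p-1)/2})$. Also $1+p(\lambda_i-1)\le\lambda_i^p$ and $\chi(\lambda_i)\ge\lambda_i^{p+1}/2$.
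- If $\lambda_i>x_*$, then $\mathcal J_i\le2\sqrt{\lambda_i}f'(x_*)\le\sqrt{\lambda_i}\,x_*^p$. Also $1+p(\lambda_i-1)\le p\lambda_i$ and $\chi(\lambda_i)\ge\lambda_ix_*^p/2$.

In both cases $\sqrt{\mathbb E\bar e_i}\;\mathcal J_i=O(\beta\sqrt R)$. Therefore
$$\mathbb E\mathcal D=O\big(k(\eta+\beta\sqrt R)\big)=O(\beta\tau).$$
Since $\mathcal D\ge0$, Markov's inequality and (13) show that, with probability at least $0.8$,
$$\sum_i\mu_i^{p/2}\le(1+Cp\varepsilon)\tau\le(1+C\varepsilon)^p\tau.$$
Rescaling $\varepsilon$ by a constant completes the proof of Theorem 1. ∎
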